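\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\EE}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\G}{\mathcal G}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\ka}{\kappa}

\title{The Tracy--Widom law has a closed form only for $\beta=1,2,4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the limit law of the largest particle in a $\beta$-ensemble can be written using Painlev\'e transcendents, algebraic operations and quadratures only when $\beta=1$, $2$ or $4$. The formulas of Tracy and Widom thus have no counterpart at any other temperature. The proof combines an expansion in Gaussian binomial moments of the counting function, a Riemann--Hilbert relation with orthogonal polynomials, and differential Galois theory.
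\end{abstract}

\section{Introduction}

Fix $\beta>0$, put $\ka=\beta/2$, and take $N$ points $x_1>\dots>x_N$ with joint density proportional to
\[
 |\Delta(x)|^{\beta}\prod_{j=1}^N e^{-\ka x_j^2/2},\qquad \Delta(x)=\prod_{i<j}(x_j-x_i).
\]
For $\beta=1,2,4$ these are the eigenvalues of the Gaussian orthogonal, unitary and symplectic ensembles. The rescaled points $\lambda_j=N^{1/6}(x_j-2\sqrt N)$ converge jointly in law for every $\beta$ \cite{RRV}. Write $\N_s$ for the number of points above $s$, at finite $N$ or in the limit. The Tracy--Widom law is the limiting probability
\[
 F_\beta(s)=P(\N_s=0),
\]
and the same law arises for general potentials \cite{BEY,KRV}.

This function is the Janossy density of level zero for a half-line. For unitary ensembles, Rider and Zhou \cite{RZ} wrote the limit law of each subsequent eigenvalue as $F_2$ times a finite sum of integrated determinants. They regarded the answer as unfinished while it was not expressed through known special functions. The benchmark is the following set of formulas \cite{TW1,TW3}. Let $u$ solve $u''=tu+2u^3$ with $u\sim\mathrm{Ai}$ at $+\infty$, and let $\sigma=(u')^2-tu^2-u^4$. Then
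\begin{equation}\label{TW}
\begin{gathered}
 F_2(s)=\exp\Bigl(-\int_s^\infty\sigma\Bigr),\qquad
 F_1(s)=F_2(s)^{1/2}\exp\Bigl(-\frac12\int_s^\infty u\Bigr),\\
 F_4(2^{-2/3}s)=F_2(s)^{1/2}\cosh\Bigl(\frac12\int_s^\infty u\Bigr).
\end{gathered}
\end{equation}
Ram\'irez, Rider and Vir\'ag \cite[Section 3]{RRV} posed the problem of finding the analogue of these closed formulas for general $\beta$. We prove that there is none.

To say what is excluded, call a solution $\mathsf y(t)$ of a second order algebraic differential equation a \emph{transcendent} if it has the following property.

\medskip
(P) \ Over any differential field containing $\C(t)$, the extension generated by $\mathsf y$ has transcendence degree $0$ or $2$.
\medskip

\noindent By the irreducibility theorems for the six Painlev\'e equations, (P) holds for all their solutions except the classical ones, which satisfy first order equations over $\C(t)$. See \cite{U,UW} and the account in \cite{NP}. In particular $u$ is a transcendent, and $u,u'$ are algebraically independent over $\C(t)$ \cite{UW}.

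\begin{definition}\label{def}
Let $\K_0\supset\C(s)$ be a differential field of meromorphic functions on a disc. A function has a \emph{closed form} over $\K_0$ if, on a smaller disc, it lies in the last field of a finite tower $\K_0\subset\K_1\subset\cdots$. Here $\K_{i+1}=\K_i\langle y\rangle$ is generated by a function $y$ and its derivatives, and one of the following holds:

\smallskip
{\rm(a)} $y$ is algebraic over $\K_i$;

{\rm(b)} $y'=ay+b$ with $a,b\in\K_i$;

{\rm(c)} $y=\mathsf y(\phi)$ with $\phi\in\K_i$ and $\mathsf y$ a transcendent.
\end{definition}

Step (b) covers integrals, exponentials and logarithms. Any number of Painlev\'e transcendents may be used, with any parameters and with nested arguments. We will see that $F_\beta$ is real analytic, so the definition applies to it near any real point.

\begin{theorem}\label{main}
The function $F_\beta$ has a closed form over $\C(s)$ if and only if $\beta\in\{1,2,4\}$.
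\end{theorem}

Irrational $\beta$ is excluded by Proposition \ref{irr}. For rational $\beta$ the obstruction is a Galois group.

\begin{theorem}\label{galois}
Let $\beta=2p/q$ with $p,q$ coprime, and let $\K=\C(s)\langle\sigma(p^{2/3}s)\rangle$. Then $F_\beta$ satisfies a homogeneous linear differential equation over $\K$. The Galois group of the equation of least order has solvable identity component if and only if $pq\le2$.
\end{theorem}

The condition $pq\le2$ comes from two exponents. The right tail of $F_\beta$ decays like $\exp(-\frac23\cdot2\ka s^{3/2})$. For integer $\beta$, the first term of its expansion oscillates at $-\infty$ with phases that differ by $\frac23\cdot2|s|^{3/2}$. Solvability forces both $2\ka$ and $2$ to be multiples of $p$.

Section 2 collects estimates on the counting function. Section 3 expands $F_\beta$ at $+\infty$ and disposes of irrational $\beta$. Section 4 derives the linear equation. The two theorems are proved in Section 5, given an analytic continuation established in Section 6 and a property of the first coefficient established in Section 7.

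\medskip
\noindent{\bf Remark.} The closest earlier work starts from the partial differential equation of Bloemendal and Vir\'ag \cite{BV}. Rumanov \cite{Ru} used Lax pairs for it at even $\beta$. Under some heuristic assumptions he expressed $F_6$ through $u$ and an auxiliary system, which comes from a linear system of rank three. This representation is studied further in \cite{GIKM,Li,IP}. A different special role of rational $\beta$ appears in \cite{BH}.

Several of our tools are borrowed. Lemma \ref{local} follows \cite{BMP}. The contour integrals of Section 4 are the screening operators of \cite{TK,Fe}, and the choice of exponent there was suggested by the $\mathfrak{sl}_2$ symmetry of logarithmic minimal models \cite{FGST,TWo}. Treating exponential scalings and Stokes maps as Galois automorphisms is due to Ramis; see \cite{vdPS}, our reference for differential Galois theory. Testing solvability near a special solution is the idea of Morales and Ramis, applied to Painlev\'e II in \cite{CW}. The treatment of step (c) follows Umemura \cite{U}.

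\subsection{The case $\beta=6$ and the scope of the result}

Grava, Its, Kapaev and Mezzadri \cite{GIKM} ask whether Rumanov's auxiliary system can be integrated. His formula builds $F_6$ by quadratures from $u$ and one solution of that system. Granting the formula, Theorem \ref{main} shows that this solution cannot be obtained from Painlev\'e transcendents and quadratures.

Two limits of the result should be stated. Solutions of second order linear equations, such as Airy or Bessel functions, are not admitted as separate building blocks in Definition \ref{def}, and we do not rule out formulas that use them. Also, we prove that the Galois group is not solvable but do not identify it.

\section{The counting function and first estimates}

Throughout, $A=4\ka/3$, $\|\cdot\|_m$ is the $L^m$ norm, and constants $C$ do not depend on $N$. The points $\lambda_j$ have density proportional to $|\Delta(\lambda)|^{2\ka}\prod e^{-2\ka U(\lambda_j)}$, where $U(\lambda)=N^{1/3}\lambda+\frac14N^{-1/3}\lambda^2$. For $\eta=\IM z>0$ put
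\[
 \zeta(z)=e^{-U(z)}\prod_j(z-\lambda_j),\quad w=\frac{\zeta'}{\zeta},\quad
 W_m=\sum_j\frac1{(z-\lambda_j)^m},\quad r=\Bigl(z+\frac{z^2}{4N^{2/3}}\Bigr)^{1/2}.
\]
Taking imaginary parts shows that
\begin{equation}\label{herg}
 \IM w<0,\qquad \sum_j|z-\lambda_j|^{-2}\le|w|/\eta .
\end{equation}
For a function $H$ of the points, define
\[
 \mathcal L_zH=\bigl(\ka(w^2-r^2)+(1-\ka)W_2\bigr)H+\sum_j\frac{\partial_{\lambda_j}H}{z-\lambda_j}.
\]
Integration by parts along the vector field $(z-\lambda_j)^{-1}$ gives the loop equations
\begin{equation}\label{loop}
 E\,\mathcal L_zH=0,\qquad \partial_sE[f(\N_s)H]=(z-s)\,E[f(\N_s)\,\mathcal L_zH].
\end{equation}
In the second, the left side comes from the boundary terms at $\lambda_j=s$.

\begin{lemma}\label{local}
Let $\mathcal C=\{z:\IM z\ge\max(1,|\RE z|)\}$. For $z\in\mathcal C$ with $|z|\le N^{2/3}$ and all integers $m\ge1$, we have $\|w+r\|_{2m}\le C\sqrt m/|z|$.
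\end{lemma}

\begin{proof}
Let $P=w^2-r^2$, $X=\|P\|_{2m}$ and $Y=\|w\|_{2m}/\eta$. Take $H=P^{m-1}\bar P^m$ in \eqref{loop}. By \eqref{herg} and H\"older's inequality, $\ka X^2\le|1-\ka|XY+4mY^2$. Since $\eta^2Y^2\le X+|r|^2$, this gives
\[
 X\le C\bigl(m\eta^{-2}+\sqrt m\,|r|\eta^{-1}\bigr).
\]
In the stated region $\IM r\ge c|r|$, so $|w-r|\ge c|r|$ and $|w+r|\le C|w-r|$. Therefore $|w+r|\le C\min(|P|/|r|,|P|^{1/2})$. Use the first bound if $\sqrt m\le\eta|r|$ and the second otherwise.
\end{proof}

We take two facts about the limit from \cite[Theorems 1.2 and 1.3]{RRV}. First,
\begin{equation}\label{tail}
 \varpi(s):=1-F_\beta(s)=\exp\bigl(-(A+o(1))s^{3/2}\bigr),\qquad s\to+\infty.
\end{equation}
Second, $\N_s$ is distributed as the number of explosions of a diffusion that starts from $+\infty$ at time $s$ and restarts there after each explosion. The strong Markov property then yields
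\begin{equation}\label{markov}
 0<P(\N_s\ge k+1)\le\varpi(s)\,P(\N_s\ge k).
\end{equation}
For $f:\Z_{\ge0}\to\C$ of polynomial growth, let $F_{f,N}(s)$ and $F_f(s)$ denote $Ef(\N_s)$ at size $N$ and in the limit. Shifting the integration variables by $s$ shows that $F_{f,N}$ is entire.

\begin{lemma}\label{smooth}
Each real point has a complex neighborhood on which $F_{f,N}$ converges uniformly. In particular $F_f$ is real analytic. For every $j$ and $\epsilon>0$,
\begin{equation}\label{der}
 |F_f^{(j)}(s)|\le C_{j,\epsilon}(1+|s|)^j\,\|f(\N_s)\|_{1+\epsilon}.
\end{equation}
If $f$ vanishes on $\{0,\dots,k-1\}$, then $|F_f^{(j)}(s)|\le\exp(-(kA-o(1))s^{3/2})$ as $s\to+\infty$.
\end{lemma}

\begin{proof}
Take $z=i$ and $B=1+|w(i)|$, so that $|W_m|\le B$ for $m\ge2$. The operator $\mathcal L=\mathcal L_i$ is a multiplication, of size at most $CB^2$, plus the derivation $w\mapsto W_3$, $W_m\mapsto mW_{m+2}$. Give $w$ weight $1$ and $W_m$ weight $m$. Then $\mathcal L^n1$ is a polynomial of weight at most $2n$, and $|\mathcal L^n1|\le(CB^2+2n)^n$. Lemma \ref{local} gives $\|\mathcal L^n1\|_m\le C_m^n\,n!$.

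The ordered points have a log-concave density, hence so does $\lambda_1$. A tight family of log-concave laws has bounded moments of all orders. Since $\N_s\le(1+s^2+\lambda_1^2)B$, the moments of $\N_s$ are bounded too, locally uniformly in $s$.

In the local coordinate $\tau=is-s^2/2$, equation \eqref{loop} says that $\partial_\tau^nF_{f,N}=E[f(\N_s)\mathcal L^n1]$. So $F_{f,N}$ is bounded, uniformly in $N$, on a fixed disc about each real point, and Vitali's theorem gives the convergence. H\"older's inequality gives \eqref{der}. The last claim follows from \eqref{tail} and \eqref{markov}.
\end{proof}

\section{Expansion at $+\infty$}

Put $Q=e^{2\pi i\ka}$ and let $e_k(m)=\binom mk_Q$ be the Gaussian binomial coefficient. It is the sum, over $k$-subsets $J$ of $m$ points on a line, of $Q$ raised to the number of pairs formed by a point of $J$ and a larger point outside $J$. We have $e_k(m)=0$ for $m<k$, $e_k(k)=1$, $|e_k(m)|\le\binom mk$, and
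\begin{equation}\label{newton}
 x^m=\sum_ke_k(m)\prod_{j=0}^{k-1}(x-Q^j).
\end{equation}
Set $\varphi_k=F_{e_k}$. By \eqref{markov}, $\varphi_k(s)\sim P(\N_s\ge k)$ as $s\to+\infty$. Hence the $\varphi_k$ are linearly independent.

Any function $f$ on $\Z_{\ge0}$ is uniquely a sum $\sum c_ke_k$, which is finite at each point. We attach to it the formal series $\hat f=\sum c_k\varphi_k\theta^k$. Taking $x=0$ in \eqref{newton}, the indicator of $\{0\}$ gives
\[
 \hat F=\sum_k(-1)^kQ^{k(k-1)/2}\varphi_k\,\theta^k=1-\varphi_1\theta+\cdots.
\]
When $\beta=2p/q$ we also use $G(s)=F_2(p^{2/3}s)$. Its series $\hat G$ is the series $\hat F$ for $\beta=2$, evaluated at $p^{2/3}s$ and $\theta^q$.

Let $\mathcal A_k$ consist of the functions $g$, holomorphic near the closed upper half-plane, such that $g$ and each of its derivatives is
\begin{itemize}
\item $O(e^{C|s|^{3/2}})$ for some $C$ in the sector $0\le\arg s\le2\pi/3$;
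\item at most $\exp((-kA+o(1))|s|^{3/2})$ on the ray $\arg s=0$;
\item at most $\exp((kA+o(1))|s|^{3/2})$ on the ray $\arg s=2\pi/3$.
\end{itemize}
Clearly $\mathcal A_j\mathcal A_k\subset\mathcal A_{j+k}$ and $\C[s]\subset\mathcal A_0$. The next result is proved in Section 6.

\begin{proposition}\label{cont}
For every $\beta>0$ and every $k$, $\varphi_k\in\mathcal A_k$.
\end{proposition}

Since $\frac43p=qA$, the coefficient of $\theta^k$ in $\hat G$ also lies in $\mathcal A_k$. Let $\mathcal M$ be the fraction field of the complex valued real analytic functions on $\R$.

\begin{lemma}\label{transfer}
{\rm(i)} Let $P$ be a differential polynomial over $\C[s]$, and let $f_k=f\mathbf 1_{[0,k]}$. Then $P(\hat f)=0$ if and only if, for every $k$,
\begin{equation}\label{small}
 |P(F_{f_k})|\le\exp\bigl(-(k+1-o(1))As^{3/2}\bigr),\qquad s\to+\infty.
\end{equation}
In particular $P(F_\beta)=0$ implies $P(\hat F)=0$.

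{\rm(ii)} For rational $\beta$, the assignment $F_\beta\mapsto\hat F$, $G\mapsto\hat G$ embeds the differential field $\C(s)\langle F_\beta,G\rangle$ in $\mathcal M((\theta))$.
\end{lemma}

\begin{proof}
Write $P(\hat f)=\sum P_k\theta^k$, so that $P_k\in\mathcal A_k$. The function $f_k-\sum_{j\le k}c_je_j$ vanishes on $\{0,\dots,k\}$. By Lemma \ref{smooth}, $P(F_{f_k})$ and $P_0+\dots+P_k$ therefore differ by at most the right side of \eqref{small}. This proves one direction.

Conversely, assume \eqref{small} and that $P_0=\dots=P_{k-1}=0$. Then $P_k$ obeys the bound \eqref{small}. So the function $P_k(t^{2/3})e^{(k+1/2)At}$ has exponential type in $\IM t\ge0$ and decays exponentially along both halves of the real axis. By Carlson's theorem \cite[\S5.8]{Ti} it vanishes.

The same argument shows that $P(F_\beta,G)=0$ implies $P(\hat F,\hat G)=0$. For large $s$, \eqref{markov} and \eqref{der} show that both series and their $s$-derivatives converge absolutely at $\theta=1$, to $F_\beta$, $G$ and their derivatives. This gives the reverse implication, and (ii) follows.
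\end{proof}

Replacing $Q$ by $\bar Q$ gives a second basis $\bar e_k$, for which (i) holds by reflection. Comparing the two bases handles irrational $\beta$.

\begin{proposition}\label{irr}
If $\beta$ is irrational, then $F_\beta$ satisfies no algebraic differential equation.
\end{proposition}

\begin{proof}
Otherwise choose a nonzero $P$ of least degree with $P(\hat F)=0$. By minimality the linearized operator $L=\sum_j\frac{\partial P}{\partial y^{(j)}}(\hat F)\,\partial_s^j$ is not zero. Let $L_0$ be its first nonzero coefficient as a series in $\theta$.

The set $\mathcal S=\{f:P(\hat f)=0\}$ is invariant under the maps $T_\rho:e_k\mapsto\rho^ke_k$. Condition \eqref{small} does not involve $Q$, so $\mathcal S$ is also invariant under $\bar T_\tau:\bar e_k\mapsto\tau^k\bar e_k$. Let $D$ be the derivative of $\bar T_\tau$ at $\tau=1$, and write $De_k=\sum_{n\ge0}d_{k,n}e_{k+n}$. Note that $De_0=0$.

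Let $f=\mathbf 1_{\{0\}}=\sum c_ke_k$. Then $T_\rho^{-1}\bar T_\tau T_\rho f\in\mathcal S$. Its derivative at $\tau=1$ is $\sum_n\rho^{-n}h_n$, where
\[
 h_n=\sum_kc_kd_{k,n}e_{k+n}=-d_{1,n}e_{n+1}+\cdots.
\]
As $\rho\neq0$ is arbitrary, $L\hat h_n=0$ for each $n$. Thus $L_0\varphi_{n+1}=0$ whenever $d_{1,n}\ne0$. The kernel of $L_0$ is finite dimensional, so only finitely many $d_{1,n}$ are nonzero.

Since $Q$ is not a root of unity, each $e_k(m)$ is a polynomial in $Q^m$, and $e_1(m)=(1-Q^m)/(1-Q)$. We conclude that $D$ maps the function $Q^m$ to a polynomial in $Q^m$. By \eqref{newton}, the coefficient of $\bar e_n$ in $Q^{jm}$ is $b_n(j)=\prod_{l<n}(Q^j-Q^{-l})$. For $n\ge1$ we have $b_n(0)=0$, $b_n(1)\neq0$, and
\[
 \frac{b_n(j)}{b_n(1)}=\prod_{l=1}^{j-1}\frac{Q^n-Q^{-l}}{1-Q^{-l}},\qquad j\ge1 .
\]
So the coefficients of a polynomial in $Q^m$ are $O(|b_n(1)|)$ as $n\to\infty$. The coefficients of the image of $Q^m$ under $D$ are $nb_n(1)$, a contradiction.
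\end{proof}

\section{A Riemann--Hilbert problem for rational $\beta$}

From now on, except in Section 6, $\ka=p/q$. We prove the first assertion of Theorem \ref{galois}.

\begin{proposition}\label{linear}
$F_\beta$ satisfies a nonzero homogeneous linear differential equation over $\K$.
\end{proposition}

Put $a=2\sqrt N+N^{-1/6}s$ and $y_j=a-x_j$, and define
\[
 \langle H\rangle_N=\frac1{N!}\int_{(0,\infty)^N}H(y)\,|\Delta(y)|^{2\ka}\prod_je^{-\ka(y_j-a)^2/2}\,dy .
\]
Then $\langle1\rangle_N$ is a constant multiple of $P(\lambda_1\le s)$.

\subsection{Loop integrals}

\begin{lemma}\label{hankel}
Let $g$ be holomorphic near the disc $|t|\le\rho$, and continuous and rapidly decreasing on $[0,\infty)$. Then
\[
 X(\nu)=\prod_{j=0}^{l-1}\sin\pi(\nu+j\ka)\int_{0<t_1<\dots<t_l}\Delta(t)^{2\ka}\prod_bt_b^\nu\,g(t_b)\,dt
\]
extends to an entire function of $\nu$. If $\nu+(l-1)\ka=-d-1$ with $d\in\Z$, then $X(\nu)$ is a nonzero constant, independent of $g$, times the torus integral
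\begin{equation}\label{torus}
 \rho^{-ld}\int_{\mathbb T^l}|\Delta(v)|^{2\ka}\prod_bv_b^{-d}g(\rho v_b)\,|dv| .
\end{equation}
This vanishes if $l\ge1$ and $d<0$.
\end{lemma}

\begin{proof}
Let $\mu=\nu+(l-1)\ka$. Consider the path that runs from $-i\infty$ up to $-i\log\rho$, across to $2\pi-i\log\rho$, and down to $2\pi-i\infty$. Integrate
\[
 \prod_be^{i(\mu+1)\vartheta_b}g(e^{i\vartheta_b})\prod_{b<c}\Bigl(2\sin\frac{\vartheta_c-\vartheta_b}2\Bigr)^{2\ka}
\]
over points ordered along the path. The sines have nonnegative real part, and we use principal powers. The result is entire in $\nu$, and by Cauchy's theorem it is unchanged when $\rho$ decreases.

For large $\RE\nu$ let $\rho\to0$, and put $t=e^{i\vartheta}$. A pair of points then carries the phase $e^{i\pi\ka}$ or $e^{-i\pi\ka}$, according as the one with smaller $t$ is on the left or the right side. Summing over the two sides, a point with $j$ larger points contributes $2e^{i\pi\mu}\sin\pi(\mu-j\ka)$. So the integral equals $(2e^{i\pi\mu})^lX(\nu)$.

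Now let $\mu\in\Z$, with $\rho$ fixed. If some point is on a vertical side, move the one with largest $t$ to the opposite side. The integrand is unchanged and the orientation is reversed. These configurations cancel, leaving \eqref{torus}. The last claim follows by rotating all $v_b$ together.
\end{proof}

\subsection{The jump}

For $j=1,2$ put $l_j=jq-1$, $d_j=(3-j)p-1$ and $D_j=l_jd_j$. Let $S_j$ be the integral \eqref{torus} with $l=l_j$, $d=d_j$, small $\rho$, and $g$ replaced by
\[
 h(t)=e^{-\ka(z-a)t-\ka t^2/2}\prod_i\Bigl(1+\frac t{z-y_i}\Bigr)^{2\ka}.
\]
Write $\log h=\sum_{m\ge1}h_mt^m$ and give $h_m$ weight $m$. Then $S_j$ is a polynomial in the $h_m$, homogeneous of weight $D_j$. For $z\notin[0,\infty)$ define
\[
 \Phi(z)=\Bigl\langle S_1\prod_i(z-y_i)^{-p}\Bigr\rangle_N,\qquad
 \Pi(z)=\Bigl\langle S_2\prod_i(z-y_i)^{p}\Bigr\rangle_{N-q}.
\]

Order the $y_i$ along the half-line and rotate it to $e^{\mp i\pi/8}\R_+$. This continues $\Phi$ and $\Pi$ to the closed upper or lower half-plane minus the origin, with $|z-y_i|\ge c|z|$. It follows that
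\begin{equation}\label{infty}
 \Phi=O(|z|^{D_1-pN}),\qquad\Pi=O(|z|^{D_2+p(N-q)}),\qquad z\to\infty .
\end{equation}
As $z\to0$ we have $S_j=O(|z|^{-D_j})$. Label the points so that $y_1,\dots,y_q$ are the nearest to $z$. For $i>q$,
\[
 |z-y_i|^{-p}\prod_{m\le q}|y_i-y_m|^\ka\le2^p .
\]
Hence $\Phi$ and $\Pi$ are $O(|z|^{1-b})$ at the origin, where $b=pq+D_1+D_2+1$ does not depend on $N$.

\begin{lemma}\label{jump}
There is a constant $c$ such that the boundary values at $x>0$ satisfy
\[
 \Pi_+(x)=\Pi_-(x),\qquad\Phi_+(x)-\Phi_-(x)=c\,\Pi(x)\,e^{-p(x-a)^2/2}.
\]
\end{lemma}

\begin{proof}
Let $M=N+q-1$ and $\RE\nu>0$. Let $I_m$ be the part of $\langle\prod|x-y_i|^\nu\rangle_M$ in which exactly $m$ points exceed $x$. Define $T_l^\pm$ as follows. Place $l$ ordered points $x+t_b$ on $(x,\infty)$, with the weights $t_b^\nu$. Place the other $M-l$ points $y_i$ on $e^{\mp i\pi/8}\R_+$, with the factors $(x-y_i)^\nu$ and $(x+t_b-y_i)^{2\ka}$ taken on principal branches. All remaining factors are as in $\langle\cdot\rangle_M$. Rotating the ray back to $\R_+$ gives, with $\xi=e^{i\pi\nu}$,
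\[
 T_l^+=\sum_m\xi^{m-l}e_l(m)I_m,\qquad T_l^-=\sum_m(\xi Q^l)^{l-m}e_l(m)I_m .
\]
In $T_k^-$, expand $(\xi^{-2}Q^{-k})^{m-k}$ by \eqref{newton}, and use $e_k(m)e_{l-k}(m-k)=e_k(l)e_l(m)$. The result is
\[
 T_k^-=\sum_{l\ge k}e_k(l)\,T_l^+\prod_{j=0}^{l-k-1}(\xi^{-1}Q^{-k}-\xi Q^j).
\]
The $j$th factor is a constant times $\sin\pi(\nu+(k+j)\ka)$. So the functions $X_l^\pm=T_l^\pm\prod_{j<l}\sin\pi(\nu+j\ka)$ satisfy
\begin{equation}\label{XX}
 X_k^-=X_k^++\sum_{l>k}\gamma_{k,l}\,e_k(l)\,X_l^+
\end{equation}
with constants $\gamma_{k,l}$. They are entire in $\nu$, by Lemma \ref{hankel} applied to
\[
 g(t)=e^{-\ka(x+t-a)^2/2}\prod_i(x+t-y_i)^{2\ka}.
\]

Now set $\nu=2\ka-3p$. Since $Q$ is a primitive $q$th root of unity, $e_k(l)=0$ when $k\equiv-1$ and $l\not\equiv-1$ modulo $q$. For $l=jq-1$, Lemma \ref{hankel} applies with $d=(3-j)p-1$. Thus $X_l^\pm=0$ for $j\ge3$. For $j=1,2$ we have $g=g(0)h$ and $\nu+2\ka l=(2j-3)p$. Hence, up to nonzero constants,
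\[
 X_{q-1}^\pm=e^{-\ka(q-1)(x-a)^2/2}\,\Phi_\pm(x),\qquad X_{2q-1}^\pm=e^{-\ka(2q-1)(x-a)^2/2}\,\Pi_\pm(x).
\]
Take $k=2q-1$ and $k=q-1$ in \eqref{XX}.
\end{proof}

\subsection{Orthogonal polynomials}

Lemma \ref{jump} is the jump condition of Fokas, Its and Kitaev \cite{FIK} for the weight $\mathsf w(y)=e^{-p(y-a)^2/2}$ on a half-line. This is the problem analyzed in \cite{RZ}. Let $N$ be large and put $n=pN-D_1-b$. The function $R=cz^b\Pi$ is a polynomial. By \eqref{infty} its degree is at most $n-1+J$, for some $J$ independent of $N$. The function $z^b\Phi$ is the Cauchy transform of $R\,\mathsf w$, and it is $O(z^{-n})$. So $R$ is orthogonal to all polynomials of degree at most $n-2$.

Put
\[
 \tau=\int_{\R_+^n}\Delta(y)^2\prod_i\mathsf w(y_i)\,dy,\qquad
 \Psi(z)=\int_{\R_+^n}\Delta(y)^2\prod_i\frac{\mathsf w(y_i)}{z-y_i}\,dy .
\]
By partial fractions and Heine's formula, $\Psi$ is the Cauchy transform of $\pi\mathsf w$, where $\pi$ is a nonzero multiple of the orthogonal polynomial of degree $n-1$. Each $\partial_a^j(\pi\mathsf w)/\mathsf w$ is a polynomial of degree exactly $n-1+j$, again orthogonal to degrees at most $n-2$. Consequently
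\begin{equation}\label{span}
 z^b\Phi(z)=\sum_{j=0}^Jc_j(a)\,\partial_a^j\Psi(z)
\end{equation}
for some coefficients $c_j(a)$.

We expand both sides as $z\to-\infty$. Let $\mathsf p_m=\sum y_i^m$ have weight $m$, with $\mathsf p_0=N$. Differentiation in $a$, and integration by parts along $y_i^m$ for $m\ge1$, give
\begin{align*}
 \ka\langle(\mathsf p_1-Na)H\rangle_N&=\partial_a\langle H\rangle_N,\\
 \ka\langle(\mathsf p_{m+1}-a\mathsf p_m)H\rangle_N&=\Bigl\langle\Bigl(\ka\sum_{j+k=m-1}\mathsf p_j\mathsf p_k+(1-\ka)m\mathsf p_{m-1}\Bigr)H+\sum_iy_i^m\partial_iH\Bigr\rangle_N .
\end{align*}
Let $H$ be a polynomial of weight $k$ in the $\mathsf p_m$. By induction, $\langle H\rangle_N=\mathcal D\langle1\rangle_N$ for a differential operator $\mathcal D$ in $a$ of order at most $k$, with coefficients polynomial in $a$ and $N$. The coefficient of $\partial_a^k$ is $\ka^{-k}$ times the coefficient of $\mathsf p_1^k$ in $H$. In the same way $\Psi\sim\sum\Psi_kz^{-n-k}$, where each $\Psi_k$ is such an operator applied to $\tau$.

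The coefficient of $h_1^{D_1}$ in $S_1$ is not zero. To see this, take $g=e^{-t}$ in Lemma \ref{hankel}. The Laguerre form of Selberg's integral gives a nonzero multiple of $\prod_{j<l_1}1/\Gamma(-\nu-j\ka)$, and the arguments are positive at $\nu=2\ka-3p$. Therefore $z^{-D_1}S_1$ expands as a nonzero constant plus terms $z^{-k}$, $k\ge1$, whose coefficients have weight less than $k$ in the $\mathsf p_m$. Also
\[
 \prod_i(z-y_i)^{-p}=z^{-pN}\exp\Bigl(p\sum_{m\ge1}\frac{\mathsf p_m}{mz^m}\Bigr).
\]
Hence $z^b\Phi\sim\sum_kz^{-n-k}\,\mathcal D_k\langle1\rangle_N$, where $\mathcal D_k$ has order exactly $k$ and constant leading coefficient.

\subsection{Passage to the limit}

\begin{proof}[Proof of Proposition \ref{linear}]
Up to a constant, $\tau$ is the distribution function of the largest eigenvalue of the $n\times n$ unitary ensemble. Its edge variable is $t=n^{1/6}(\sqrt p\,a-2\sqrt n)$, which tends to $p^{2/3}s$. By \cite{TW2}, $\sigma_n=\partial_t\log\tau$ solves the sigma form of Painlev\'e IV. In this variable it reads
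\begin{equation}\label{PIV}
 (\sigma_n'')^2=4\sigma_n'(t\sigma_n'-\sigma_n)-4(\sigma_n')^3+n^{-2/3}(t\sigma_n'-\sigma_n)^2 .
\end{equation}
Differentiating and cancelling $\sigma_n''$ expresses $\sigma_n'''$ as a polynomial in $t,\sigma_n,\sigma_n'$.

Let $\mathcal R$ be the polynomial ring in $t,\sigma,\sigma',\sigma''$ over the convergent Laurent series in $\epsilon=N^{-1/6}$, modulo \eqref{PIV}. It is an integral domain, because the right side of \eqref{PIV} has odd degree in $\sigma'$. Each element is uniquely $P_1+\sigma''P_2$ with $P_1,P_2$ free of $\sigma''$.

The quantities $\tau^{-1}\partial_a^j\Psi_k$, for $0\le j\le J$ and $0\le k\le J+1$, are the values of a fixed matrix over $\mathcal R$. There are more values of $k$ than of $j$, so this matrix has a nonzero null vector $(v_k)$ over $\mathcal R$. By \eqref{span}, the operator $\sum v_k\mathcal D_k$ annihilates $\langle1\rangle_N$ for all large $N$. It is nonzero, because the $\mathcal D_k$ have distinct orders.

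Write this operator in the variable $s$. Multiply by a power of $\epsilon$ so that its coefficients are regular at $\epsilon=0$ and do not all vanish there. Now let $N\to\infty$, using Lemma \ref{smooth} at $\beta$ and at $2$. We obtain a linear equation for $F_\beta$ with coefficients $P_1+\sigma''P_2$, evaluated at $t=p^{2/3}s$, and not all of these are formally zero. Finally, $\sigma'=-u^2$ and $\sigma''=-2uu'$, and $u,u'$ are algebraically independent over $\C(t)$. So a formally nonzero coefficient is a nonzero function.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{galois}}

For a linear algebraic group $\G$, let $\G_*$ be the last term of the derived series of its identity component $\G^0$. It is connected, perfect and normal in $\G$. It is trivial exactly when $\G^0$ is solvable.

\begin{lemma}\label{fix}
Let $\EE/\K_0$ be a Picard--Vessiot extension with group $\G$. Then $\G_*$ fixes each element of $\EE$ that has a closed form over $\K_0$. The same holds for towers of steps {\rm(a)} and {\rm(b)} inside any differential field with constants $\C$ that contains $\EE$.
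\end{lemma}

\begin{proof}
Put $\EE_i=\EE\K_i$ and $\G_i=\mathrm{Gal}(\EE_i/\K_i)\subset\G$. Then $\G_{i+1}$ is the subgroup of $\G_i$ that fixes $\EE_i\cap\K_{i+1}$. We show by induction that $\G_*\subset\G_i$, which proves the lemma.

In step (a) the index of $\G_{i+1}$ is finite. In step (b), $\K_{i+1}$ lies in a Picard--Vessiot extension of $\K_i$ with solvable group. The perfect group $\G_*$ acts trivially on the intersection of that extension with $\EE_i$.

In step (c) we claim that $\dim\G_{i+1}=\dim\G_i$. If not, the transcendence degree of $y,y'$ is smaller over $\EE_i$ than over $\K_i$. By (P), applied with the derivation $d/d\phi$, these degrees are $0$ and $2$. So the minimal polynomial of $y$ over $\EE_i$ has a coefficient that is transcendental over $\K_i$. A connected group is generated by its connected one dimensional subgroups. Hence some such subgroup $\mathcal H\subset\G_i$ moves this coefficient. Now $\EE_i$ has transcendence degree one over the fixed field $\EE_i^{\mathcal H}$. By (P), $y$ is algebraic over $\EE_i^{\mathcal H}$, and then so is the coefficient. It is therefore fixed by the connected group $\mathcal H$, a contradiction.
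\end{proof}

Let $\mathbb A$ be the field generated over $\C(s)$ by the solutions of the Airy equation $y''=p^2sy$ and their derivatives. Let $\Lambda$ be the smallest subfield of the algebraic closure $\bar{\mathcal M}$ that contains $\mathbb A$ and is closed under steps (a) and (b) within $\bar{\mathcal M}$. The following is proved in Section 7.

\begin{proposition}\label{first}
If $\varphi_1\in\Lambda$, then $pq\le2$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{galois}]
By Proposition \ref{linear} there is an operator $L$ of least order over $\K$ with $LF_\beta=0$. Let $\G$ be its Galois group. The $\G$-orbit of $F_\beta$ spans the solution space. If $F_\beta$ has a closed form, then $\G_*$ fixes $F_\beta$ by Lemma \ref{fix}. Being normal, $\G_*$ fixes the whole orbit, and so it is trivial. By \eqref{TW}, this applies when $pq\le2$.

Conversely, suppose that $\G^0$ is solvable. By the Lie--Kolchin theorem, $L=(\partial-a_m)\cdots(\partial-a_1)$ with each $a_j$ algebraic over $\K$.

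We claim that the embedding of Lemma \ref{transfer} maps $\K$ into $\Lambda((\theta))$. In the variable $t=p^{2/3}s$, the function $v=\sigma'$ satisfies
\[
 v'''-4tv'-2v=-12vv' .
\]
Its image satisfies the same equation and has no constant term in $\theta$. The operator on the left annihilates products of two Airy functions. Variation of parameters now shows, one power of $\theta$ at a time, that the coefficients of the image of $v$ lie in $\Lambda$. One more integration gives the claim.

As $\Lambda$ is algebraically closed, the embedding of $\K$ extends to send the $a_j$ to Puiseux series in $\theta$ over $\Lambda$. Put $y_0=\hat F$ and $y_j=(\partial-a_j)y_{j-1}$, so that $y_m=0$. Suppose that $y_j$ has its coefficients in $\Lambda$, and consider the equation $y_{j-1}'=a_jy_{j-1}+y_j$. If $a_j$ has no negative powers of $\theta$, each coefficient of $y_{j-1}$ arises from the earlier ones by a step (b). If $a_j$ has negative powers, each coefficient is a rational expression over $\Lambda$ in the earlier ones and their derivatives. In both cases $y_{j-1}$ has its coefficients in $\Lambda$.

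Descending to $j=1$ we find that $\varphi_1\in\Lambda$. Proposition \ref{first} gives $pq\le2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\beta=1,2,4$ use \eqref{TW}. Conversely, suppose that $F_\beta$ has a closed form. It then lies in a differential field of finite transcendence degree, so it satisfies an algebraic differential equation. By analyticity this equation holds on all of $\R$. Proposition \ref{irr} shows that $\beta=2p/q$ is rational. As in the preceding proof $\G_*$ is trivial, so $pq\le2$ by Theorem \ref{galois}. Thus $\beta\in\{1,2,4\}$.
\end{proof}

\section{Existence of the continuation}

We prove Proposition \ref{cont}, for arbitrary $\beta>0$. For $y\in\R^{N-l}$ put $\zeta_y(z)=e^{-U(z)}\prod_i(z-y_i)$. Let $\mu_l$ be the multiple of $|\Delta(y)|^{2\ka}\prod e^{-2\ka U(y_i)}dy$ for which
\begin{equation}\label{palm}
 E\sum_{x}\Theta(x,y)=\iint\Theta(x,y)\,|\Delta(x)|^{2\ka}\prod_{b=1}^l|\zeta_y(x_b)|^{2\ka}\,dx\,\mu_l(dy).
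\end{equation}
Here the sum runs over $l$-tuples $x$ of distinct points of the ensemble, and $y$ denotes the remaining points.

\subsection{An integral formula}

Let $s<0$. In the subset formula for $e_k(\N_s)$, split $J$ into $l$ points in $(s,0]$ and $k-l$ points in $(0,\infty)$. Define $\zeta_y^{2\ka}$ in the upper half-plane using principal powers of $z-y_i$. Its boundary value at $x$ carries one factor $Q$ for each $y_i>x$. So \eqref{palm} shows that $\varphi_{k,N}=F_{e_k,N}$ is given by
\begin{equation}\label{formula}
 \varphi_{k,N}(s)=\sum_{l=0}^k\frac{(-s)^{l+\ka l(l-1)}}{l!\,Q^{l(k-l)}}\int_{[0,1]^l}|\Delta(v)|^{2\ka}H_l(sv)\,dv,
\end{equation}
where
\[
 H_l(x)=\int e_{k-l}(\N_0(y))\prod_{b=1}^l\zeta_y(x_b)^{2\ka}\,\mu_l(dy).
\]
Both sides of \eqref{formula} are holomorphic in the upper half-plane and continuous up to $\R$. They agree on $s<0$, so they agree for all $\IM s\ge0$.

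\subsection{Bounds}

Let $K(y)=\int_{[0,1]^l}|\Delta(x)|^{2\ka}\prod|\zeta_y(x_b)|^{2\ka}dx$. By \eqref{palm}, for any function $\Theta$ of $y$,
\begin{equation}\label{move}
 \int\Theta(y)\,\mu_l(dy)=E\sum_{x\in[0,1]^l}\frac{\Theta(y)}{K(y)} .
\end{equation}
By \eqref{herg} the sum has at most $(2|w(i)|)^l$ terms. For real $y_j$,
\[
 \int_0^1\log\Bigl|\frac{x-y_j}{i-y_j}\Bigr|\,dx\ge\RE\frac{1/2-i}{i-y_j}-\frac C{|i-y_j|^2}.
\]
Sum this over $j$, add the linearization of $-U$ at $i$, and use \eqref{herg} and Jensen's inequality. For each term of \eqref{move} we get
\[
 K(y)\ge|\zeta_y(i)|^{2\ka l}\,e^{-C(1+|w(i)|)} .
\]

For $\IM x\ge0$, let $x^*$ be the lowest point of $\mathcal C$ on or directly above $x$. The modulus $|\zeta_y|$ increases along vertical lines. Also $|\zeta_y(x^*)/\zeta_y(i)|\le C|\zeta(x^*)/\zeta(i)|$, since the removed points lie in $[0,1]$. Hence
\[
 |H_l(x)|\le E\Bigl[e^{C(1+|w(i)|)}(1+\N_0)^k\prod_{b=1}^l\Bigl|\frac{\zeta(x_b^*)}{\zeta(i)}\Bigr|^{2\ka}\Bigr].
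\]

Integrate Lemma \ref{local} along the segment from $i$ to $z\in\mathcal C$. For $N$ large, locally uniformly in $z$, this gives
\[
 \log|\zeta(z)/\zeta(i)|=-\tfrac23\RE z^{3/2}+Y_z,\qquad\|Y_z\|_{2m}\le C\sqrt m\,\log(2+|z|).
\]
Thus $Y_z$ is sub-Gaussian. So is $w(i)$, and $\N_0$ has bounded moments. H\"older's inequality yields
\[
 |H_l(x)|\le C\prod_{b=1}^l\exp\bigl(-A\RE(x_b^*)^{3/2}+C\log^2(2+|x_b|)\bigr).
\]

Insert this in \eqref{formula}. Together with Lemma \ref{smooth}, it shows that the $\varphi_{k,N}$ are locally bounded near the closed upper half-plane. By Vitali's theorem they converge there to a continuation of $\varphi_k$. The limit is $O(e^{C|s|^{3/2}})$, and in $\mathcal C$ it is at most $\exp((kA+o(1))|s|^{3/2})$. The bounds on the positive axis are given by Lemma \ref{smooth}.

It remains to bound the derivatives off the axis. Cauchy's estimate does this at distance at least $\frac12$ from $\R$. Near a point $s_0\ge0$, apply the maximum principle to $\varphi_k^{(j)}(s)((s-s_0)^2-1)^j$ on the upper unit half-disc about $s_0$. On the diameter use \eqref{der}. On the arc $|(s-s_0)^2-1|=2\IM s$, which compensates for the factor $(\IM s)^{-j}$ in Cauchy's estimate. This completes the proof of Proposition \ref{cont}. \qed

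\section{Properties of the first coefficient}

We prove Proposition \ref{first}. By \eqref{formula},
\begin{equation}\label{one}
 \varphi_{1,N}'(z)=-\int\zeta_y(z)^{2\ka}\,\mu_1(dy),\qquad\IM z\ge0 .
\end{equation}

\subsection{An equation without finite singularities}

\begin{lemma}\label{ode}
For $\ka=p/q$, the function $\varphi_1$ satisfies a monic linear differential equation with polynomial coefficients.
\end{lemma}

\begin{proof}
On the ring $\C[\alpha_1,\alpha_2,\dots]$ consider the operators
\[
 L_{-n}=\frac{\nu+(\ka-1)(n-1)}{\sqrt{2\ka}}\,\alpha_n+\frac12\sum_{j=1}^{n-1}\alpha_j\alpha_{n-j}+\sum_{k\ge1}k\,\alpha_{n+k}\frac{\partial}{\partial\alpha_k},\qquad n\ge1 .
\]
These are the negative Virasoro modes of a Fock module. We use the following theorem of Feigin and Fuchs \cite{FF}; see also \cite{TK,IK}. Let $\nu=m_1-m_2\ka$ with integers $m_1,m_2\ge0$, and let $d=(m_1+1)(m_2+1)$. Then the singular vector of degree $d$ in the Verma module maps to zero in the Fock module. That is, the constant $1$ is annihilated by an operator
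\[
 S=L_{-1}^d+\bigl(\text{other products }L_{-n_1}\cdots L_{-n_k}\text{ with }n_1+\dots+n_k=d\bigr).
\]
For example, $S=L_{-1}^2-\ka^{-1}L_{-2}$ when $\nu=1$. The theorem applies to $\nu=2\ka=2p-(2q-2)\ka$.

Put $w_y=\zeta_y'/\zeta_y$ and $\alpha_k=\sqrt{2\ka}\,w_y^{(k-1)}(z)/(k-1)!$. For a polynomial $H$ in the $\alpha_k$, let $[H]=\int\zeta_y(z)^\nu H\,\mu_1(dy)$. Direct differentiation gives $[L_{-1}H]=\partial_z[H]$. Next apply the loop equation at a second point $z'$ to the function $\zeta_y(z)^\nu H$, and expand in $z'-z$. This gives
\[
 \sum_{n\ge2}(z'-z)^{n-2}\,[L_{-n}H]=\bigl(\ka z'+R_N(z')\bigr)[H],
\]
where $R_N$ is a quadratic polynomial, independent of $H$, whose coefficients tend to zero.

So each $L_{-n}$ with $n\ge2$ acts under $[\,\cdot\,]$ as multiplication by a polynomial in $z$. Then $[S1]=0$ is a monic equation of order $d$ for the function \eqref{one}. Its coefficients are polynomials of bounded degree that converge as $N\to\infty$. Lemma \ref{smooth} lets us pass to the limit.
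\end{proof}

\subsection{The admissible exponents}

Let $L$ now be the operator of least order over $\C(s)$ that annihilates $\varphi_1$. By Lemma \ref{ode}, all its solutions are entire. Its formal solutions at infinity carry exponentials $e^{\mathsf q(s)}$, with $\mathsf q$ a polynomial in a root of $s$. These $\mathsf q$ are its \emph{determining factors}.

\begin{lemma}\label{exps}
If $\varphi_1\in\Lambda$, then each determining factor of $L$ is $\frac23jp\,s^{3/2}$, with $j\in\Z$, plus a polynomial in $s$.
\end{lemma}

\begin{proof}
Let $\EE$ be generated over $\mathbb A$ by the solutions of $L$ and their derivatives, and let $\G=\mathrm{Gal}(\EE/\C(s))$. The elements of $\EE$ are meromorphic on $\C$. Those algebraic over $\C(s)$ are therefore rational, and so $\G$ is connected. It maps onto the group $SL_2$ of the Airy equation, with kernel $\mathcal H=\mathrm{Gal}(\EE/\mathbb A)$.

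By Lemma \ref{fix}, $\mathcal H_*$ fixes $\varphi_1$. It is normal in $\G$, so it fixes all solutions of $L$ and is trivial. Thus $\mathcal H^0$ is the radical of $\G$. Since $SL_2$ is simply connected, the reductive quotient of $\G$ is the product of this $SL_2$ and a torus.

Every composition factor of the differential module of $L$ is therefore a symmetric power of the Airy module, tensored with a module of rank one. The first has determining factors $\frac23jp\,s^{3/2}$. The determining factor of the second is a polynomial in $s$.
\end{proof}

\subsection{The two tails}

\begin{proof}[Proof of Proposition \ref{first}]
Assume $\varphi_1\in\Lambda$, and let $m$ be the order of $L$. By the Hukuhara--Turrittin theorem \cite{vdPS}, on the positive axis
\[
 \log\bigl|(\varphi_1,\varphi_1',\dots,\varphi_1^{(m-1)})\bigr|=\RE\mathsf q(s)+O(\log s)
\]
for some determining factor $\mathsf q$. Since $\varphi_1\sim\varpi$, \eqref{tail} and Lemma \ref{smooth} show that the left side is $-(A+o(1))s^{3/2}$. By Lemma \ref{exps}, $A=\frac43p/q$ lies in $\frac23p\Z$. So $q$ divides $2$, and $n=\beta$ is an integer.

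Now \eqref{one} is a multiple of the $n$th moment of the characteristic polynomial, times a Gaussian factor. The duality of \cite{BF} writes this moment as an $n$-fold integral, whose edge limit is computed in \cite{DL}. It follows that $\varphi_1'$ is a nonzero multiple of
\[
 \int\Delta(z)^{2/\ka}\prod_{b=1}^ne^{i(z_b^3/3+sz_b)}\,dz .
\]
The points are ordered along a graph over $\R$ whose ends lie in the sectors of decay.

For $s=-x<0$ put $z=\sqrt x\,v$, and use the contour $v=t+i(|t|-1)$, $t\in\R$. It passes through the two saddles $v=\pm1$. On its two halves, $\RE[\,i(v^3/3-v)]\le-\frac23|v\mp1|^2$. Laplace's method gives the expansion
\[
 \varphi_1'(-x)\sim\sum_{j=0}^ne^{\frac23i(2j-n)x^{3/2}}\,x^{\gamma_j}\bigl(c_{j,0}+c_{j,1}x^{-3/4}+\cdots\bigr),\qquad x\to+\infty,
\]
with real $\gamma_j$, and the expansion may be differentiated. The $j$th term comes from placing $j$ points near $-1$ and the rest near $+1$. Its leading coefficient is a nonzero multiple of a product of two Gaussian integrals with positive integrands, so $c_{j,0}\neq0$.

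Terms with different frequencies cannot cancel. Hence the operator of least order for $\varphi_1'$ annihilates each of these formal series. Its determining factors are among those of $L$. Lemma \ref{exps} then gives $n-2j\in p\Z$ for $j=0$ and $j=1$, so $p$ divides $2$. As $p$ and $q$ are coprime, $pq\le2$.
\end{proof}

\end{document}
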